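\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title{On the Entropy Decay Rate of the\\ Kinetic Fokker--Planck Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast the relative entropy decays along the kinetic
Fokker--Planck equation on a closed Riemannian manifold with a smooth
potential. At every friction $\gamma$, the best exponential rate over all
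data of finite entropy is $2\min\{\lambda(\gamma),\gamma\}$, where
$\lambda(\gamma)$ is the $L^{2}$ spectral gap. Over data that also have a
velocity moment of order $k>2$, it is $\min\{2\lambda(\gamma),k\gamma\}$. We
then find the sharp asymptotics of these rates at low and at high friction,
with prefactors that do not depend on the friction. This answers a question
of Villani. At high friction the limit is governed by the heat equation, and
at low friction by the eigenfunctions of the Hamiltonian flow. The proofs
combine a time-averaged entropy inequality with a truncation argument that
removes its additive defect at no cost in the rate.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge1$,
and let $U$ be a smooth function on $M$ with $\min U=0$. On the tangent
bundle $TM$, consider the energy and the Gibbs probability measure
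\[
\cE(x,v):=\tfrac12|v|^{2}+U(x),\qquad
d\mu:=Z^{-1}e^{-\cE}\,d\mathrm{vol}(x)\,dv.
\]
Let $\xi$ be the Hamiltonian vector field of $\cE$, which generates the
geodesic flow when $U=0$. Let $\nabla_{V}$ and $\Delta_{V}$ be the gradient and
the Laplacian in the velocity $v\in T_{x}M$. A particle that follows $\xi$ in
a heat bath with friction $\gamma>0$ has a law $h\,d\mu$ that obeys the kinetic
Fokker--Planck equation
\begin{equation}
\partial_{t}h+\xi h=\gamma(\Delta_{V}h-v\cdot\nabla_{V}h).\label{eq:kfp}
\end{equation}
We write $P_{t}h$ for the solution with initial value $h$. The relative
entropy and the vertical Fisher information of a probability density $h$ are
\[
H(h):=\int h\log h\,d\mu,\qquad I(h):=\int\frac{|\nabla_{V}h|^{2}}{h}\,d\mu.
\]
Integration by parts gives $\frac{d}{dt}H(P_{t}h)=-\gamma I(P_{t}h)$. Since $I$
vanishes on every function of $x$ alone, this identity does not by itself
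give a rate.

Rates in $L^{2}(\mu)$ have been studied extensively. H\'erau and Nier
\cite{HerauNier} obtained exponential decay for confining potentials in
Euclidean space. The rate is known to be of order $\min\{\gamma,1/\gamma\}$ in
many settings; see, e.g., \cite{IOS,CLW}. On closed manifolds, the convergence
of the low-lying spectrum at high friction is due to Bismut and Lebeau
\cite{BL}, and was refined by Nier, Sang and White \cite{NSW2}. Ren and Tao
\cite{RT} treated the model with unit speed.

Less is known about entropy. In Euclidean space, Villani \cite{V09} proved
exponential decay under a bounded Hessian and a logarithmic Sobolev
inequality. Arnold and Erb \cite{AE} found the sharp rate for linear drifts,
and Lu \cite{Lu} found its sharp order for convex potentials. On compact
manifolds, Villani \cite{V26} recently proved that there are $s_{0}(n)$ and
$\nu(M)>0$ such that the entropy is $O(e^{-\nu t})$ whenever the initial law
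has a velocity moment of order $s_{0}$. Among the open problems in
\cite{V26}, he asks for the asymptotics of the rate at very low and at very
high friction. He predicts that the latter is determined by the heat
equation, and points out that the existing work on high friction leaves the
$L^{1}$ (entropy) theory untouched.

To make the problem precise, put $\jv:=(1+|v|^{2})^{1/2}$ and measure the size
of a probability density by
\[
D_{2}(h):=H(h),\qquad D_{k}(h):=H(h)+\int\jv^{k}h\,d\mu\quad\text{for real }k>2.
\]
(Finite entropy already implies a finite second moment.) For $k\ge2$, define
\begin{equation}
\eta_{k}(t):=\sup_{0<D_{k}(h)<\infty}\frac{H(P_{t}h)}{D_{k}(h)},\qquad
\Lambda_{k}(\gamma):=-\lim_{t\to\infty}\frac1t\log\eta_{k}(t).\label{eq:rate}
\end{equation}
The existence of the limit is part of our result.

\medskip\noindent\textbf{Question 1.} \textit{What is $\Lambda_{k}(\gamma)$? In
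particular, is it twice the $L^{2}$ spectral gap?}

\medskip\noindent\textbf{Question 2.} \textit{How does $\Lambda_{k}(\gamma)$
behave as $\gamma\to0$ and as $\gamma\to\infty$? Do the limiting rates hold
with prefactors independent of $\gamma$?}

\medskip We answer both questions for all $(M,g,U)$ and all $k\ge2$.

\subsection{Why Does the Entropy Rate Matter?}

\begin{enumerate}
\item Entropy applies to far more initial laws than the $L^{2}(\mu)$ norm,
which is finite only under a Gaussian-type decay in velocity. By Pinsker's
inequality, it also controls the total variation distance.
\item Entropy decay is not a formal consequence of spectral information. We
will see that on a negatively curved manifold at low friction, $\Lambda_{2}$
is about half of what the spectrum suggests.
\item The relaxation time diverges in both friction limits. A bound on that
time scale is useful only if its prefactor is controlled as well.
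\end{enumerate}

\subsection{Our Contributions}

\begin{enumerate}
\item We express $\Lambda_{k}(\gamma)$ exactly in terms of the spectral gap, at
every friction and with no curvature assumption.
\item We identify both friction limits, with uniform prefactors. For $U=0$ we
reduce the low friction constant to the first integrals of the geodesic flow.
\item The method has two steps. We first prove entropy decay up to an additive
constant, uniformly in $\gamma$. The local input is a comparison with the
Kolmogorov equation, a device of Pascucci and Polidoro \cite{PP}; averaging
over time windows follows the spirit of \cite{AAMN,CLW}. We then remove the
constant by an abstract argument. Tightening a defective inequality with a
spectral gap goes back to Rothaus \cite{Rothaus}; see \cite{Salez,GW} for recent
links between hypercontractivity and entropy contraction. Our argument needs
neither reversibility nor hypercontractivity, and it preserves the rate. It
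uses a splitting related to the enlargement method of \cite{GMM}.
\end{enumerate}
Table~\ref{tab} lists the rates. The constants $\kappa$ and $\lambda_{1}$ are
defined in Section~\ref{sec:main}.

\begin{table}[h]
\centering
\caption{Sharp exponential rates of the relative entropy.}\label{tab}
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Friction} & \textbf{Finite entropy} & \textbf{With a moment of order $k>2$} & \textbf{Result}\\
\hline\hline
Fixed $\gamma$ & $2\min\{\lambda(\gamma),\gamma\}$ & $\min\{2\lambda(\gamma),k\gamma\}$ & Theorem \ref{thm:exact}\\
\hline
$\gamma\to0$ & $\sim2\min\{\kappa,1\}\,\gamma$ & $\sim\min\{2\kappa,k\}\,\gamma$ & Theorem \ref{thm:limits}\\
\hline
$\gamma\to\infty$ & $\sim2\lambda_{1}/\gamma$ & $\sim2\lambda_{1}/\gamma$ & Theorem \ref{thm:limits}\\
\hline
\end{tabular}
\end{table}

\subsection{Organization}

Section~\ref{sec:main} states the results, and Section~\ref{sec:prelim}
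collects the tools. Section~\ref{sec:defect} proves entropy decay up to a
defect, Section~\ref{sec:tight} removes the defect, and
Section~\ref{sec:gap} treats the spectral gap. The three theorems are proved
in Sections~\ref{sec:pf1}--\ref{sec:pf3}. The appendix contains the proofs of
two local lemmas.

\section{Main Results}\label{sec:main}

\subsection{Fixed friction}

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the complex space
$L^{2}(\mu)$, and let $L_{0}^{2}$ be the subspace of functions with mean zero.
Put
\[
N:=\nabla_{V}^{*}\nabla_{V}=-\Delta_{V}+v\cdot\nabla_{V},\qquad A_{\gamma}:=\xi+\gamma N,
\]
so that $P_{t}=e^{-tA_{\gamma}}$. The spectral gap $\lambda(\gamma)$ is the
infimum of the real parts of the spectrum of $A_{\gamma}$ on $L_{0}^{2}$. It is
positive by Proposition~\ref{prop:gap} below.

\begin{thm}\label{thm:exact}
For all $\gamma>0$ and $k\ge2$, the limit in \eqref{eq:rate} exists, and
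\[
\Lambda_{k}(\gamma)=\min\{2\lambda(\gamma),k\gamma\}.
\]
In particular, for every $a<2\min\{\lambda(\gamma),\gamma\}$ there is $C$ such
that $H(P_{t}h)\le Ce^{-at}H(h)$ for all probability densities $h$ and all
$t\ge0$.
\end{thm}

The two terms come from two obstructions. Small bounded perturbations of
equilibrium decay no faster than the spectrum allows. A small amount of mass
at a very high speed must first be slowed down by the friction.

\subsection{Low and high friction}

Let $\nu\propto e^{-U}d\mathrm{vol}$ be the position marginal of $\mu$. Let
$\lambda_{1}$ be the first nonzero eigenvalue of
$\Delta_{U}:=-\Delta+\nabla U\cdot\nabla$ on $L^{2}(\nu)$. For
$\omega\in\mathbb{R}$, define
\[
\cZ_{\omega}:=\{h\in L_{0}^{2}:\ \nabla_{V}h\in L^{2}(\mu),\ \xi h=i\omega h\text{ in distributions}\},
\]
and set
\begin{equation}
\kappa:=\inf\big\{\|\nabla_{V}h\|^{2}:\ \omega\in\mathbb{R},\ h\in\cZ_{\omega},\ \|h\|=1\big\}.\label{eq:kappa}
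\end{equation}
The centered energy lies in $\cZ_{0}$, with $\|\nabla_{V}\cE\|^{2}=n$ and
$\Var\cE\ge n/2$. Hence $\kappa\le2$. We will see that $\kappa>0$.

\begin{thm}\label{thm:limits}
For every $k\ge2$,
\begin{equation}
\lim_{\gamma\to0}\frac{\Lambda_{k}(\gamma)}{\gamma}=\min\{2\kappa,k\},\qquad
\lim_{\gamma\to\infty}\gamma\Lambda_{k}(\gamma)=2\lambda_{1}.\label{eq:limits}
\end{equation}
Moreover, for every $\eps\in(0,1)$ there are $C,\gamma_{0}>0$, depending only
on $(M,g,U,k,\eps)$, such that the following hold for all probability
densities $h$ and all $t\ge0$.
\begin{enumerate}
\item If $\gamma\le\gamma_{0}$, then
$H(P_{t}h)\le C\exp\big(-(1-\eps)\min\{2\kappa,k\}\,\gamma t\big)D_{k}(h)$.
\item If $\gamma\ge1/\gamma_{0}$, then
$H(P_{t}h)\le C\exp\big(-(1-\eps)\,2\lambda_{1}t/\gamma\big)H(h)$.
\end{enumerate}
\end{thm}

In the diffusive time $t/\gamma$, the high friction rate tends to $2\lambda_{1}$.
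This is the long-time entropy rate of the heat equation
$\partial_{t}\rho=-\Delta_{U}\rho$, as predicted in \cite{V26}.

\begin{rem}
The constants $C$ and $\gamma_{0}$ are not explicit, because
Proposition~\ref{prop:gap} is proved by compactness.
\end{rem}

\subsection{Geodesic flows}

Suppose that $U=0$ and $n\ge2$. Equip the unit tangent bundle $SM$ with its
Liouville probability measure, and let $\nabla_{S}$ be the gradient along its
fibers. Let $\sigma$ be the infimum of $\int_{SM}|\nabla_{S}\varphi|^{2}$ over all
$\varphi\in L^{2}(SM)$ that have mean zero and norm one and are invariant under
the geodesic flow. We use the convention $\inf\emptyset=\infty$.

\begin{thm}\label{thm:geod}
If $U=0$ and $n\ge2$, then
\[
\kappa=\min\Big\{2,\ \sqrt{\sigma+\tfrac{(n-2)^{2}}{4}}-\tfrac{n-2}{2}\Big\}.
\]
\end{thm}

\begin{example}
On a flat torus, expansion in Fourier series shows that the invariant
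functions depend only on the direction of $v$. Hence $\sigma=n-1$ and
$\kappa=1$. So $\Lambda_{k}(\gamma)\sim2\gamma$ as $\gamma\to0$, for every $k$.
\end{example}

\begin{example}
If $M$ has negative sectional curvature, then the geodesic flow is ergodic
\cite{Anosov}. Hence $\sigma=\infty$, $\kappa=2$, and
$\Lambda_{k}(\gamma)\sim\min\{4,k\}\gamma$. For all small $\gamma$ we have
$\Lambda_{2}(\gamma)=2\gamma$ exactly, while $2\lambda(\gamma)\sim4\gamma$. So the
second part of Question~1 has a negative answer.
\end{example}

\section{Notations and Preliminaries for Proofs}\label{sec:prelim}

Integrals without an indicated measure are taken with respect to $\mu$. For
$b\ge0$, put $\Ent b:=\int b\log(b/\int b)$. Put $\Phi(s):=s\log s-s+1$, so that
$H(h)=\Ent h=\int\Phi(h)$ for probability densities. Constants denoted by $C$
may change from line to line. In this section and the next, they never depend
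on $\gamma$.

We use the following standard facts; see \cite{HelfferNier,NSW1,V26}. The field
$\xi$ preserves $\mu$ and $\cE$. The closure of $A_{\gamma}$ from
$C_{c}^{\infty}(TM)$ is m-accretive, its adjoint is the closure of
$-\xi+\gamma N$, and on its domain
\begin{equation}
\re\langle A_{\gamma}h,h\rangle=\gamma\|\nabla_{V}h\|^{2}.\label{eq:energy}
\end{equation}
The semigroup $P_{t}$ is Markov: it preserves positivity, constants and
$\mu$-integrals. Thus it acts on $L^{1}(\mu)$ and decreases the entropy. If $h$
is bounded above and away from zero, then $P_{t}h$ is smooth for $t>0$, and
$H(P_{t}h)$ is absolutely continuous with derivative $-\gamma I(P_{t}h)$. The
integrations by parts behind these facts are justified by cutoffs
$\chi(\cE/R)$, which commute with $\xi$ and have vertical gradient
$O(R^{-1/2})$. The same cutoffs admit test functions of polynomial growth
in $v$.

We also use four classical results.
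\begin{itemize}
\item Gross's inequality \cite{Gross}: for the standard Gaussian measure
$\mathsf{G}$, we have
$\Ent_{\mathsf{G}}h\le\frac12\int|\nabla h|^{2}/h\,d\mathsf{G}$.
\item The Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN}: let $A$ be
m-accretive on a Hilbert space. If $(A-\zeta)^{-1}$ exists and is uniformly
bounded on $\{\re\zeta\le b\}$, then $\|e^{-tA}\|\le Ce^{-bt}$.
\item Wei's theorem \cite[Theorem 1.3]{Wei}: for such $A$,
\begin{equation}
\|e^{-tA}\|\le e^{\pi/2-t\Psi},\qquad
\Psi:=\inf\{\|(A-i\omega)h\|:\ \omega\in\mathbb{R},\ h\in\mathrm{Dom}\,A,\ \|h\|=1\}.\label{eq:wei}
\end{equation}
\item Stability of isolated eigenvalues \cite[Section IV.3]{Kato}: if compact
operators $R_{\gamma}$ converge in norm to $R_{0}$, then every nonzero
eigenvalue of $R_{0}$ is a limit of eigenvalues of $R_{\gamma}$.
\end{itemize}

The first lemma controls moments. Put $W_{k}:=(1+\cE)^{k/2}$, which is
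comparable to $\jv^{k}$.

\begin{lem}\label{lem:mom}
For $k\ge2$ and $\eps\in(0,1)$, there is $C$ such that for all $\gamma>0$,
$t\ge0$ and $h\ge0$,
\[
\int W_{k}P_{t}h\le e^{-(1-\eps)k\gamma t}\int W_{k}h+C\int h.
\]
\end{lem}
\begin{IEEEproof}
Since $|v|^{2}=2(1+\cE)+O(1)$,
\[
-NW_{k}=\tfrac k2(1+\cE)^{\frac k2-1}(n-|v|^{2})+\tfrac k2\big(\tfrac k2-1\big)(1+\cE)^{\frac k2-2}|v|^{2}
\le-(1-\eps)kW_{k}+C.
\]
For bounded $h$ we have $\frac{d}{dt}\int W_{k}P_{t}h=-\gamma\int(NW_{k})P_{t}h$,
because $\xi W_{k}=0$. Gr\"onwall's lemma gives the claim, and monotone
convergence extends it to all $h\ge0$.
\end{IEEEproof}

For a probability density $h$, let $f:=Z^{-1}e^{-\cE}h$ be the density with
respect to $d\mathrm{vol}\,dv$. Define
\[
S(h):=\int f\log f\,d\mathrm{vol}\,dv=H(h)-\int\cE h-\log Z,\qquad m_{2}(h):=\int|v|^{2}h.
\]
Gaussian integration by parts gives
$m_{2}=n+\int v\cdot\nabla_{V}h\le n+\sqrt{m_{2}I}$. Hence, for bounded $h$,
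\begin{equation}
m_{2}(h)\le2n+I(h).\label{eq:m2}
\end{equation}
The next lemma says that, on average over a unit time window, $S$ is only
logarithmic in the Fisher information.

\begin{lem}\label{lem:window}
There is $C$ such that for all $\gamma>0$ and all probability densities $h$
bounded above and away from zero,
\[
\int_{0}^{1}S(P_{t}h)\,dt\le C+C\log\Big(1+(1+\gamma^{2})\int_{0}^{1}I(P_{t}h)\,dt\Big).
\]
\end{lem}

The last lemma is a version of the usual kinetic compactness (cf.\
\cite{AAMN}) that is uniform in a frequency parameter.

\begin{lem}\label{lem:compact}
Let $\omega_{j}\in\mathbb{R}$, and suppose that
$(\xi-i\omega_{j})h_{j}=\nabla_{V}^{*}Y_{j}+r_{j}$ in distributions, where
$h_{j}$, $\nabla_{V}h_{j}$, $Y_{j}$ and $r_{j}$ are bounded in $L^{2}(\mu)$. Then a
subsequence of $(h_{j})$ converges in $L^{2}(\mu)$. If its limit is nonzero,
then $\omega_{j}$ is bounded along this subsequence.
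\end{lem}

Lemmas~\ref{lem:window} and~\ref{lem:compact} are proved in the appendix.

\section{Entropy Decay up to a Defect}\label{sec:defect}

\begin{prop}\label{prop:defect}
For every $\eps\in(0,1)$, there is $C$ such that the following hold for all
$\gamma>0$, all $t\ge0$ and all bounded $h\ge0$.
\begin{enumerate}
\item With $a=\min\{2(1-\eps)\gamma,\,1/(\eps\gamma)\}$, we have
$\Ent P_{t}h\le Ce^{-at}\Ent h+C\int h$.
\item With $a=\gamma/(\eps(1+\gamma^{2}))$, we have
$\Ent P_{t}h\le Ce^{-at}\Ent h+C\int\jv^{2}h$.
\end{enumerate}
\end{prop}

\begin{IEEEproof}
By homogeneity and approximation, we may assume that $h$ is a probability
density bounded away from zero. Write $y(t)=H(P_{t}h)$, and let $I$, $S$ and
$m_{2}$ be evaluated at $P_{t}h$. In both cases,
\begin{equation}
a\le2/\eps,\qquad a(1+\gamma^{2})\le3\gamma/\eps.\label{eq:abounds}
\end{equation}
Put $w_{0}=1$ in the first case and $w_{0}=\int\jv^{2}h$ in the second. We claim
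that there is a function $\Sigma(t)\ge0$ such that, for every $\delta>0$ and
every integer $j\ge0$,
\begin{equation}
ay-\gamma I\le a\Sigma-\eps\gamma I,\qquad
\int_{j}^{j+1}\Sigma\,dt\le C_{\delta}w_{0}+\delta(1+\gamma^{2})\int_{j}^{j+1}I\,dt.\label{eq:claim}
\end{equation}

In the first case, let $\Sigma$ be the entropy of the position marginal
relative to $\nu$. Gross's inequality in each fiber gives $y\le I/2+\Sigma$.
Since $a/2\le(1-\eps)\gamma$, the first inequality in \eqref{eq:claim} follows.
Let $\rho$ be the density of the position marginal with respect to
$\mathrm{vol}$. The entropy of $f$ relative to $\rho(x)$ times the centered
Gaussian of covariance $(1+m_{2})\mathrm{Id}$ is nonnegative. Therefore
\[
\Sigma\le\int\rho\log\rho\,d\mathrm{vol}+C\le S+\tfrac n2\log(1+m_{2})+C.
\]
Lemma~\ref{lem:window}, \eqref{eq:m2} and Jensen's inequality now bound
$\int_{j}^{j+1}\Sigma\,dt$ by $C+C\log(1+(1+\gamma^{2})\int_{j}^{j+1}I\,dt)$. This
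implies the second inequality in \eqref{eq:claim}.

In the second case, take $\Sigma=y$. The first inequality is then trivial. By
Lemma~\ref{lem:mom}, $y\le S+Cw_{0}$, so the second follows from
Lemma~\ref{lem:window}.

We have $(e^{at}y)'=e^{at}(ay-\gamma I)$. Choose $\delta=\eps^{2}e^{-2/\eps}/3$
and integrate over $[j,j+1]$. By \eqref{eq:abounds} and \eqref{eq:claim},
\begin{align*}
e^{a(j+1)}y(j+1)-e^{aj}y(j)
&\le e^{aj}\Big(ae^{a}C_{\delta}w_{0}+\big(ae^{a}\delta(1+\gamma^{2})-\eps\gamma\big)\int_{j}^{j+1}I\,dt\Big)\\
&\le Cw_{0}\,ae^{aj}\le Cw_{0}\big(e^{a(j+1)}-e^{aj}\big).
\end{align*}
Summing gives $y(j)\le e^{-aj}y(0)+Cw_{0}$. Since $y$ is nonincreasing and
$a\le2/\eps$, the bound extends to all $t\ge0$ with a factor $e^{2/\eps}$.
\end{IEEEproof}

\section{Removing the Defect}\label{sec:tight}

In this section, $(P_{t})$ is any Markov semigroup that preserves a probability
measure $\mu$.

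\begin{prop}\label{prop:tight}
Let $w,W\ge1$ be functions such that $w\le\delta W+c_{\delta}$ for every
$\delta>0$, with constants $c_{\delta}$. Suppose that there are $a>0$ and
$C_{0}\ge1$ such that for all $t\ge0$,
\begin{align}
\Ent P_{t}b&\le C_{0}e^{-at}\Ent b+C_{0}\int wb&&\text{for bounded }b\ge0,\label{eq:h1}\\
\int WP_{t}b&\le C_{0}e^{-at}\int Wb+C_{0}\int b&&\text{for }b\ge0,\label{eq:h2}\\
\Var P_{t}u&\le C_{0}e^{-at}\Var u&&\text{for }u\in L^{2}(\mu).\label{eq:h3}
\end{align}
Then for every $\eps\in(0,1)$ and every probability density $h$,
\[
H(P_{t}h)\le Ce^{-(1-\eps)at}\Big(H(h)+\int W(h-2)_{+}\Big),\qquad t\ge0,
\]
where $C$ depends only on $C_{0}$, $\eps$ and $(c_{\delta})$. If $w=W=1$, then
\eqref{eq:h2} may be omitted, and so may the term $\int W(h-2)_{+}$.
\end{prop}

\begin{IEEEproof}
Rescale time so that $a=1$. Put $\psi(s):=|s|\log(1+|s|)$ and
$F(u):=\int\psi(u)$. The function $\psi$ is convex and increasing in $|s|$. It
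satisfies $\psi(s)\le s^{2}$ and $\psi(s+s')\le2\psi(s)+2\psi(s')$. There is also
an absolute constant $c>0$ with
\begin{equation}
c\,\psi(s)\le\Phi(1+s)\le2\psi(s),\qquad s\ge-1.\label{eq:psi}
\end{equation}

\emph{Step 1: Bounded functions.} Let $0\le b\le e^{\beta}$ with $\beta\ge1$, and
suppose that $m:=\int b\in(0,1]$. Put $L:=\log(1/m)$ and $u:=P_{t}b$, so that
$0\le u\le e^{\beta}$. For $0\le s\le\beta$ we have
$s\le\frac{\beta}{\beta+L}(s+L)$. Taking $s=\log u$ where $u>1$, we get
\[
\log(1+u)\le1+\frac{\beta}{\beta+L}\log\Big(1+\frac um\Big).
\]
Moreover, $\int u\log(1+u/m)\le\Ent u+m$ and $\Ent b\le m(\beta+L)$. Hence
\eqref{eq:h1} gives
\begin{equation}
F(P_{t}b)\le C_{0}e^{-t}\beta m+(C_{0}+2)\int wb.\label{eq:step1}
\end{equation}
The factor $\log(1/m)$ has disappeared, which is what allows us to handle
small masses.

\emph{Step 2: General functions.} Let $b\ge0$ with $\int b\le1$. Write
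$b=\sum_{i\ge0}b^{(i)}$, where $b^{(0)}=b\mathbf{1}_{\{b\le e\}}$ and
$b^{(i)}=b\mathbf{1}_{\{2^{i-1}<\log b\le2^{i}\}}$ for $i\ge1$. The masses
$m_{i}=\int b^{(i)}$ satisfy $\sum_{i}2^{i}m_{i}\le\int b+2F(b)$. Convexity with
the weights $2^{-i-1}$ shows that for $s_{i}\ge0$,
\[
\psi\Big(\sum_{i}s_{i}\Big)\le\sum_{i}s_{i}\log(1+2^{i+1}s_{i})\le\sum_{i}\big(\psi(s_{i})+(i+1)s_{i}\big).
\]
Fix $T>0$. Apply this with $s_{i}=P_{T}b^{(i)}$, and use \eqref{eq:step1} with
$\beta=2^{i}$. Since $i+1\le e^{-T}2^{i}+C(T)$, we obtain
\[
F(P_{T}b)\le2(C_{0}+1)e^{-T}F(b)+(C_{0}+2)\int wb+C(T)\int b.
\]
Define $Q(b):=F(b)+\int Wb$. Use $w\le e^{-T}W+c_{e^{-T}}$ and add \eqref{eq:h2}.
The result is
\begin{equation}
Q(P_{T}b)\le C_{1}e^{-T}Q(b)+C_{2}\int b,\label{eq:step2}
\end{equation}
where $C_{1}=2C_{0}+2$, and $C_{2}$ depends only on $C_{0}$, $T$ and
$(c_{\delta})$.

\emph{Step 3: Repeated truncation.} Choose $T$ so large that
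$2C_{1}e^{-T}\le\theta:=e^{-(1-\eps)T}$. Then choose $K$ so large that
$2C_{2}\le\theta\log(1+K)$. Define
\[
b_{0}=(h-2)_{+},\quad u_{0}=\min\{h,2\},\qquad
b_{j+1}=(P_{T}b_{j}-K)_{+},\quad u_{j+1}=\min\{P_{T}b_{j},K\}.
\]
All the $b_{j}$ have mass at most one. Put $D:=H(h)+\int Wb_{0}$, which we may
assume to be finite. By \eqref{eq:psi}, $Q(b_{0})\le CD$ and
$\Var u_{0}\le\|u_{0}-1\|^{2}\le CD$.

Let $e_{j}:=Q(P_{T}b_{j})$. By construction, $Q(b_{j+1})\le e_{j}$ and
$\int b_{j+1}\le e_{j}/\log(1+K)$. Thus \eqref{eq:step2} gives
$e_{j+1}\le\theta e_{j}$, as well as $e_{0}\le CD$. It follows that
\[
F(b_{j})+\int b_{j}\le C\theta^{j}D,\qquad
\Var u_{j+1}\le\|u_{j+1}\|^{2}\le K\int b_{j}\le C\theta^{j}D.
\]
By induction, $P_{jT}h=b_{j}+r_{j}$ with $r_{j}=\sum_{i\le j}P_{(j-i)T}u_{i}$. Since
$\theta>e^{-T}$, \eqref{eq:h3} yields
\[
\sqrt{\Var r_{j}}\le C\sum_{i\le j}e^{-(j-i)T/2}\theta^{i/2}\sqrt D\le C\theta^{j/2}\sqrt D.
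\]
Finally, $\int r_{j}=1-\int b_{j}$. By \eqref{eq:psi},
\[
H(P_{jT}h)\le2F(r_{j}-1+b_{j})\le4\Var r_{j}+4\Big(\int b_{j}\Big)^{2}+4F(b_{j})\le C\theta^{j}D.
\]
The monotonicity of $H$ covers the intermediate times. If $w=W=1$, then
\eqref{eq:h2} is automatic and $\int(h-2)_{+}\le CH(h)$.
\end{IEEEproof}

\section{The Spectral Gap}\label{sec:gap}

In this section all operators act on $L_{0}^{2}$, and $\Psi(\gamma)$ is the
quantity in \eqref{eq:wei} for $A=A_{\gamma}$. Clearly
$\Psi(\gamma)\le\lambda(\gamma)$.

\begin{prop}\label{prop:gap}
The following statements hold.
\begin{enumerate}
\item $A_{\gamma}$ has compact resolvent and $\lambda(\gamma)>0$. For every
$b<\lambda(\gamma)$, we have $\|P_{t}\|_{L_{0}^{2}\to L_{0}^{2}}\le C(\gamma,b)e^{-bt}$.
\item $\kappa>0$. As $\gamma\to0$, both $\Psi(\gamma)/\gamma$ and
$\lambda(\gamma)/\gamma$ tend to $\kappa$.
\item As $\gamma\to\infty$, both $\gamma\Psi(\gamma)$ and $\gamma\lambda(\gamma)$
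tend to $\lambda_{1}$.
\end{enumerate}
\end{prop}

This proposition is auxiliary. Statement~1 is standard, and the spectral
limit in Statement~3 is known \cite{BL,NSW2}. Statement~2 is a hypoelliptic
analogue of the large drift theorem of Franke, Hwang, Pai and Sheu
\cite{FHPS}; see also \cite{CKRZ}. We prove all three, since we need the limits
of $\Psi$ for the uniform prefactors.

We will use the following observation twice:
\begin{equation}
h\in\cZ_{\omega}\ \text{ and }\ \nabla_{V}h=0\quad\Longrightarrow\quad h=0.\label{eq:rigid}
\end{equation}
Indeed, such an $h$ depends only on $x$, and $v\cdot\nabla h=i\omega h$ for all
$v$. So $h$ is constant, and its mean is zero.

\subsection{Fixed friction}

Compactness of the resolvent follows from \eqref{eq:energy} and
Lemma~\ref{lem:compact}. Suppose that $\|h_{j}\|=1$ and
$(A_{\gamma}-\zeta_{j})h_{j}\to0$, with $\re\zeta_{j}$ bounded. By
\eqref{eq:energy}, $\nabla_{V}h_{j}$ is bounded. By Lemma~\ref{lem:compact},
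subsequences of $h_{j}$ and $\zeta_{j}$ converge, and the limit of $\zeta_{j}$ is
an eigenvalue because $A_{\gamma}$ is closed. There are no imaginary
eigenvalues, by \eqref{eq:energy} and \eqref{eq:rigid}. Hence
$\lambda(\gamma)>0$. The same argument bounds the resolvent uniformly on
$\{-1\le\re\zeta\le b\}$ for $b<\lambda(\gamma)$, and accretivity bounds it on
$\{\re\zeta\le-1\}$. The Gearhart--Pr\"uss theorem completes the proof of
Statement~1.

\subsection{Low friction}

By Lemma~\ref{lem:compact}, the infimum in \eqref{eq:kappa} is attained, say at
$h_{*}\in\cZ_{\omega_{*}}$. Thus $\kappa>0$ by \eqref{eq:rigid}.

Suppose that $\gamma_{j}\to0$, $\|h_{j}\|=1$ and
$\|(A_{\gamma_{j}}-i\omega_{j})h_{j}\|/\gamma_{j}\to s<\infty$. By \eqref{eq:energy},
$\|\nabla_{V}h_{j}\|^{2}\le s+o(1)$. By Lemma~\ref{lem:compact}, a subsequence
converges to a unit vector $h$ in some $\cZ_{\omega}$, with
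$\|\nabla_{V}h\|^{2}\le s$. Hence $s\ge\kappa$, and so
$\liminf\Psi(\gamma)/\gamma\ge\kappa$.

For the opposite bound, put
$R_{\gamma}:=(1+\gamma^{-1}(A_{\gamma}-i\omega_{*}))^{-1}$. Define $R_{0}u$ as the
unique $h\in\cZ_{\omega_{*}}$ such that
\begin{equation}
\langle h,\varphi\rangle+\langle\nabla_{V}h,\nabla_{V}\varphi\rangle=\langle u,\varphi\rangle
\qquad\text{for all }\varphi\in\cZ_{\omega_{*}}.\label{eq:weak}
\end{equation}
The operator $R_{0}$ is compact by Lemma~\ref{lem:compact}. The Euler--Lagrange
equation of $h_{*}$ reads $R_{0}h_{*}=h_{*}/(1+\kappa)$.

Let $\gamma_{j}\to0$, let $u_{j}\to u$ weakly, and put $h_{j}=R_{\gamma_{j}}u_{j}$.
Then $\|h_{j}\|^{2}+\|\nabla_{V}h_{j}\|^{2}=\re\langle u_{j},h_{j}\rangle$ is bounded,
and
\[
(\xi-i\omega_{*})h_{j}=\gamma_{j}(u_{j}-h_{j}-Nh_{j}).
\]
So every subsequence of $(h_{j})$ has a further subsequence that converges in
$L^{2}(\mu)$ to some $h\in\cZ_{\omega_{*}}$. For $\varphi\in\cZ_{\omega_{*}}$, the
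identity
\[
\langle(A_{\gamma}-i\omega_{*})h',\varphi\rangle=\gamma\langle\nabla_{V}h',\nabla_{V}\varphi\rangle
\]
holds for $h'\in C_{c}^{\infty}$. By \eqref{eq:energy}, it extends to the domain
of $A_{\gamma}$. Therefore the pair $(h_{j},u_{j})$ satisfies the equation in
\eqref{eq:weak}, and $h=R_{0}u$.

We have shown that $R_{\gamma_{j}}u_{j}\to R_{0}u$ strongly whenever $u_{j}\to u$
weakly. Since $R_{0}$ is compact, this implies $\|R_{\gamma}-R_{0}\|\to0$. Hence
$R_{\gamma}$ has an eigenvalue that tends to $1/(1+\kappa)$. Equivalently,
$A_{\gamma}$ has an eigenvalue $i\omega_{*}+\gamma(\kappa+o(1))$. So
$\limsup\lambda(\gamma)/\gamma\le\kappa$, which proves Statement~2.

\subsection{High friction}

Let $\Pi$ denote the Gaussian average over each fiber. Suppose that
$\gamma_{j}\to\infty$, that $h_{j}$ and $J_{j}:=\gamma_{j}\nabla_{V}h_{j}$ are bounded,
and that $(A_{\gamma_{j}}-i\omega_{j})h_{j}\to0$ in $L^{2}(\mu)$. Suppose also that
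either $\|h_{j}\|=1$ for all $j$ or $\omega_{j}=0$ for all $j$. By
Lemma~\ref{lem:compact}, along a subsequence, $h_{j}\to h$ strongly,
$\omega_{j}\to\omega$, and $J_{j}\to J$ weakly. The limit $h$ depends only on $x$,
and $(\xi-i\omega)h=-\nabla_{V}^{*}J$. Test this equation with $v\cdot Y(x)$,
where $Y$ is a smooth vector field on $M$. Since
$\Pi\xi(v\cdot Y)=\dv Y-Y\cdot\nabla U$ and $\Pi(v\cdot Y)=0$, we obtain
\begin{equation}
h\in H^{1}(M),\qquad\nabla h=-\Pi J.\label{eq:fick}
\end{equation}

Now let $\|h_{j}\|=1$ and
$\gamma_{j}\|(A_{\gamma_{j}}-i\omega_{j})h_{j}\|\to s<\infty$. By \eqref{eq:energy},
$\|J_{j}\|^{2}\le s+o(1)$. So \eqref{eq:fick} gives
$\lambda_{1}\le\|\nabla h\|^{2}\le\|J\|^{2}\le s$. Hence
$\liminf\gamma\Psi(\gamma)\ge\lambda_{1}$.

Next put $R_{\gamma}:=(1+\gamma A_{\gamma})^{-1}$ and
$R_{\infty}:=(1+\Delta_{U})^{-1}\Pi$. Let $u_{j}\to u$ weakly and
$h_{j}=R_{\gamma_{j}}u_{j}$. Then
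$\|h_{j}\|^{2}+\|J_{j}\|^{2}=\re\langle u_{j},h_{j}\rangle$ is bounded and
$A_{\gamma_{j}}h_{j}\to0$, so \eqref{eq:fick} applies. For a smooth function
$\varphi(x)$, integration by parts gives
\[
\langle u_{j}-h_{j},\varphi\rangle=\gamma_{j}\langle A_{\gamma_{j}}h_{j},\varphi\rangle
=-\gamma_{j}\langle h_{j},v\cdot\nabla\varphi\rangle=-\langle J_{j},\nabla\varphi\rangle.
\]
In the limit, $\langle u-h,\varphi\rangle=\langle\nabla h,\nabla\varphi\rangle$, that
is, $h=R_{\infty}u$. As before, $\|R_{\gamma}-R_{\infty}\|\to0$. So $A_{\gamma}$ has
an eigenvalue $(\lambda_{1}+o(1))/\gamma$, which proves Statement~3.

\section{Proof of Theorem \ref{thm:exact}}\label{sec:pf1}

\subsection{Upper bound on $\eta_{k}$}

Fix $\gamma$ and $0<a<\min\{2\lambda(\gamma),k\gamma\}$. Proposition~\ref{prop:gap}
gives \eqref{eq:h3}.

If $k=2$, take $w=W=1$. Statement~1 of Proposition~\ref{prop:defect}, with
small $\eps$, gives \eqref{eq:h1}. If $k>2$, take $w=\jv^{2}$ and $W=W_{k}$. Then
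Statement~2 of that proposition, with small $\eps$, gives \eqref{eq:h1}, and
Lemma~\ref{lem:mom} gives \eqref{eq:h2}.

In both cases, Proposition~\ref{prop:tight} shows that $\eta_{k}(t)\le Ce^{-a't}$
for every $a'<a$, and hence for every $a'<\min\{2\lambda(\gamma),k\gamma\}$.

\subsection{Lower bounds on $\eta_{k}$}

Let $\zeta$ be an eigenvalue of $A_{\gamma}$ on $L_{0}^{2}$, and let
$\varphi\in L_{0}^{2}$ be an eigenfunction of $A_{\gamma}^{*}$ for $\bar\zeta$.
Choose a real function $u$ with mean zero such that $|u|\le1/2$ and
$\langle u,\varphi\rangle\ne0$. Then $|P_{t}u|\le1/2$, and $\Phi(1+s)\ge s^{2}/3$
for $|s|\le1/2$. Therefore
\[
H(P_{t}(1+u))\ge\tfrac13\|P_{t}u\|^{2}\ge\frac{|\langle u,\varphi\rangle|^{2}}{3\|\varphi\|^{2}}\,e^{-2t\re\zeta}.
\]
This shows that $\limsup(-t^{-1}\log\eta_{k}(t))\le2\lambda(\gamma)$.

For the second bound, let $t$ be large and put $R:=2t^{2}e^{2\gamma t}$. Let
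$h_{R}$ be the normalized indicator of $\{R\le\cE\le R+1\}$. This set has
measure at least $e^{-2R}$, so $H(h_{R})\le2R$. Put $\delta:=R^{-k/2}$ and
$h:=1-\delta+\delta h_{R}$. By convexity, $D_{k}(h)\le C$, uniformly in $t$.
Since $U\ge0$,
\[
\frac{d}{ds}\int\cE P_{s}h_{R}=\gamma\int(n-|v|^{2})P_{s}h_{R}\ge-2\gamma\int\cE P_{s}h_{R}.
\]
Hence $\int\cE P_{t}h_{R}\ge2t^{2}$. Apply Young's inequality
$\Phi(s)\ge s\Theta-(e^{\Theta}-1)$ with $\Theta=\frac12(\cE-t^{2})_{+}$. It gives
\[
H(P_{t}h)\ge\delta\int\Theta P_{t}h_{R}-e^{-t^{2}/2}\int e^{\cE/2}
\ge\tfrac12\delta t^{2}-Ce^{-t^{2}/2}.
\]
Thus $\eta_{k}(t)\ge c\,t^{2-k}e^{-k\gamma t}$ for large $t$, with $c>0$. Together
with the previous bounds, this proves the theorem.

\section{Proof of Theorem \ref{thm:limits}}\label{sec:pf2}

The limits \eqref{eq:limits} follow from Theorem~\ref{thm:exact} and
Proposition~\ref{prop:gap}. For the uniform bounds, we check the hypotheses of
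Proposition~\ref{prop:tight} with a constant $C_{0}$ that does not depend on
$\gamma$. Its conclusion, applied with $\eps/2$, then gives the claims, since
$(1-\eps/2)^{2}\ge1-\eps$.

\subsection{Case of small $\gamma$}

Take $a=(1-\eps/2)\min\{2\kappa,k\}\gamma$. For small $\gamma$, we have
$a\le2\Psi(\gamma)$ by Proposition~\ref{prop:gap}. So \eqref{eq:wei} gives
\eqref{eq:h3} with the constant $e^{\pi}$.

If $k=2$, take $w=W=1$ and use Statement~1 of Proposition~\ref{prop:defect}
with $\eps/2$. Its rate is $2(1-\eps/2)\gamma\ge a$ when $\gamma\le1$.

If $k>2$, take $w=\jv^{2}$ and $W=W_{k}$. Use Statement~2 of
Proposition~\ref{prop:defect} with $1/(2k)$ in place of $\eps$. Its rate is at
least $k\gamma\ge a$ when $\gamma\le1$. Lemma~\ref{lem:mom} with $\eps/2$ gives
\eqref{eq:h2}.

\subsection{Case of large $\gamma$}

Take $a=(1-\eps/2)\,2\lambda_{1}/\gamma$ and $w=W=1$. For large $\gamma$, we again
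have $a\le2\Psi(\gamma)$, which gives \eqref{eq:h3} with the constant $e^{\pi}$.
Use Statement~1 of Proposition~\ref{prop:defect} with $1/(2+2\lambda_{1})$ in
place of $\eps$. For large $\gamma$, its rate is $(2+2\lambda_{1})/\gamma\ge a$.
This gives \eqref{eq:h1} and completes the proof.

\section{Proof of Theorem \ref{thm:geod}}\label{sec:pf3}

Write $r=|v|$. Then $\mu$ is the product of the Liouville measure on $SM$ and
the probability measure $d\pi\propto r^{n-1}e^{-r^{2}/2}dr$. Moreover, $\xi=rX$,
where $X$ generates the geodesic flow on $SM$, and
$|\nabla_{V}h|^{2}=|\partial_{r}h|^{2}+r^{-2}|\nabla_{S}h|^{2}$.

If $h\in\cZ_{\omega}$, then $Xh(r,\cdot)=(i\omega/r)h(r,\cdot)$ for almost every
$r$. The operator $X$ has at most countably many eigenvalues, since its
eigenspaces are orthogonal. Hence $\cZ_{\omega}=\{0\}$ for $\omega\ne0$.

Let $s>0$, and let $u$ be a real function with
$\int(u'^{2}+u^{2}/r^{2}+u^{2})\,d\pi<\infty$. Expanding the square and integrating
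by parts gives
\begin{equation}
\int\Big(u'^{2}+\frac{s(s+n-2)}{r^{2}}u^{2}\Big)d\pi
=s\int u^{2}d\pi+\int\Big(u'-\frac{su}{r}\Big)^{2}d\pi.\label{eq:square}
\end{equation}
The boundary terms vanish along suitable sequences $r\to0$ and $r\to\infty$.
Let $\ell\in[0,\infty]$ be the solution of $\ell(\ell+n-2)=\sigma$. We must show
that $\kappa=\min\{2,\ell\}$.

Let $\varphi$ be admissible in the definition of $\sigma$, with
$\int_{SM}|\nabla_{S}\varphi|^{2}<\infty$. This integral is positive, because an
invariant function of $x$ alone is constant. Write it as $s(s+n-2)$ with
$s>0$. Then $r^{s}\varphi\in\cZ_{0}$, and its Rayleigh quotient is $s$ by
\eqref{eq:square}. Hence $\kappa\le\min\{2,\ell\}$. In particular, $\sigma>0$.

Conversely, let $h\in\cZ_{0}$. Write $h=\bar h(r)+\tilde h$, where $\bar h(r)$ is
the mean of $h(r,\cdot)$ over $SM$. The two parts are orthogonal, and so are
their vertical gradients. The spectrum of $N$ on radial functions is
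$\{0,2,4,\dots\}$, so $\|\nabla_{V}\bar h\|^{2}\ge2\|\bar h\|^{2}$. If
$\sigma=\infty$, then $\tilde h=0$. Otherwise, put
$u(r)=\|\tilde h(r,\cdot)\|_{L^{2}(SM)}$. Since $\tilde h(r,\cdot)$ is invariant
and has mean zero, \eqref{eq:square} with $s=\ell$ gives
\[
\|\nabla_{V}\tilde h\|^{2}\ge\int\Big(u'^{2}+\frac{\sigma}{r^{2}}u^{2}\Big)d\pi\ge\ell\|\tilde h\|^{2}.
\]
Therefore $\kappa\ge\min\{2,\ell\}$.

\appendices

\section{Proof of Lemma \ref{lem:window}}

We first put the equation in a local form, which is also used in the next
appendix. In a chart with the induced coordinates $(x,v)$, we have
$\xi=v\cdot\nabla_{x}+B\cdot\nabla_{v}$. Let $p(x,v)$ be the Lebesgue density of
$\mu$. For $x$ in a compact set, $|B|\le C\jv^{2}$ and $|\nabla_{v}p|\le C|v|p$.

Suppose that $\partial_{t}h+\xi h=\nabla_{V}^{*}Y+r$. Since $\xi$ preserves $\mu$,
the function $\tilde f=ph$ satisfies
\[
\partial_{t}\tilde f+v\cdot\nabla_{x}\tilde f=-\dv_{v}(B\tilde f+pY)+pr.
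\]
Let $\chi(x,v)$ be smooth, with compact support in $x$ inside the chart. Then
$u=\chi\tilde f$ solves the Kolmogorov equation
\begin{equation}
(\partial_{t}+v\cdot\nabla_{x}-\Delta_{v})u=\dv_{v}G+G_{0}\label{eq:kol}
\end{equation}
on $\mathbb{R}^{2n}$, where
\[
G=-\chi(B\tilde f+pY)-\nabla_{v}u,\qquad
G_{0}=\tilde f\,v\cdot\nabla_{x}\chi+\nabla_{v}\chi\cdot(B\tilde f+pY)+\chi pr.
\]
The semigroup $K_{s}$ of the left side of \eqref{eq:kol} has the kernel
\[
s^{-2n}\,\Gamma\Big(\frac{x-x'-sv'}{s^{3/2}},\frac{v-v'}{s^{1/2}}\Big),
\]
where $\Gamma$ is a fixed nondegenerate Gaussian density. The gradient of this
kernel in $v'$ has the same form, with an extra factor $s^{-1/2}$ and with
$\Gamma$ replaced by a Schwartz function. Let $q>1$ be the exponent conjugate to
$q'=8n$. Minkowski's inequality and Schur's test give
\begin{equation}
\|K_{s}\|_{L^{1}\to L^{q}}\le Cs^{-1/4},\qquad
\|K_{s}\dv_{v}\|_{L^{1}\to L^{q}}\le Cs^{-3/4},\qquad
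\|K_{s}\dv_{v}\|_{L^{2}\to L^{2}}\le Cs^{-1/2},\label{eq:kernel}
\end{equation}
and $K_{s}$ is a contraction on $L^{2}$. If $u$ is continuous in time with values
in $L^{1}$, and $G$ and $G_{0}$ are integrable, then testing \eqref{eq:kol}
against Schwartz solutions of the backward equation gives
\begin{equation}
u(t)=K_{t}u(0)+\int_{0}^{t}K_{t-s}\big(\dv_{v}G+G_{0}\big)(s)\,ds.\label{eq:duhamel}
\end{equation}

Now let $h_{t}=P_{t}h$, so that $Y=-\gamma\nabla_{V}h_{t}$ and $r=0$. Take
$\chi=\chi_{0}(x)(1+|v|_{e}^{2})^{-1}$, where $|\cdot|_{e}$ is the Euclidean norm
and $\chi_{0}$ belongs to a fixed finite partition of unity. The weight absorbs
the quadratic growth of $B$. Hence, on the support of $\chi_{0}$,
\[
|G|+|G_{0}|\le Cp\big(h_{t}+(1+\gamma)|\nabla_{V}h_{t}|\big).
\]
By the Cauchy--Schwarz inequality, $\int|\nabla_{V}h_{t}|\le\sqrt{I(h_{t})}$. So
$\|G\|_{L^{1}}+\|G_{0}\|_{L^{1}}\le C(1+(1+\gamma)\sqrt{I(h_{t})})$.

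Insert this bound and \eqref{eq:kernel} into \eqref{eq:duhamel}, integrate over
$t\in[0,1]$, and sum over the charts. With $f_{t}=Z^{-1}e^{-\cE}h_{t}$, we obtain
\begin{equation}
\int_{0}^{1}\|\jv^{-2}f_{t}\|_{L^{q}(TM)}\,dt\le C+C(1+\gamma)\Big(\int_{0}^{1}I(h_{t})\,dt\Big)^{1/2}.\label{eq:Lq}
\end{equation}
Here $L^{q}(TM)$ refers to the measure $d\mathrm{vol}\,dv$. Jensen's inequality
gives
\[
\int f_{t}\log\big(f_{t}^{q-1}\jv^{-2q}\big)\,d\mathrm{vol}\,dv\le q\log\|\jv^{-2}f_{t}\|_{L^{q}(TM)},
\]
and $\int h_{t}\log\jv^{2}\le\log(1+m_{2}(h_{t}))$. Therefore
\[
S(h_{t})\le q'\log\|\jv^{-2}f_{t}\|_{L^{q}(TM)}+q'\log\big(1+m_{2}(h_{t})\big).
\]
Integrate in $t$ and use the concavity of the logarithm. The lemma follows
from \eqref{eq:Lq} and \eqref{eq:m2}.

\section{Proof of Lemma \ref{lem:compact}}

Gaussian integration by parts gives
$\int|v|^{2}|h|^{2}\le2n\|h\|^{2}+4\|\nabla_{V}h\|^{2}$. So it is enough to prove
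precompactness of $(\chi ph_{j})$ in $L^{2}(\mathbb{R}^{2n})$, for each smooth
$\chi(x,v)$ with compact support in a chart.

The function $u_{j}(t)=e^{-i\omega_{j}t}\chi ph_{j}$ solves \eqref{eq:kol}. Its
data $u_{j}(0)$, $G(t)$ and $G_{0}(t)$ are supported in $\mathrm{supp}\,\chi$ and
are bounded in $L^{2}$, uniformly in $j$ and $t$. Apply \eqref{eq:duhamel} at
$t=1$. By \eqref{eq:kernel}, the part of the integral with $1-s<\delta$ is
$O(\sqrt\delta)$ in $L^{2}$. The remaining terms involve smooth kernels, so they
are bounded in $C^{1}$ on a ball containing $\mathrm{supp}\,\chi$, uniformly in
$j$. Since $\delta$ is arbitrary, $(u_{j}(1))$ is precompact in $L^{2}$. As
$|e^{i\omega_{j}}|=1$, so is $(\chi ph_{j})$.

Finally, if $|\omega_{j}|\to\infty$ along a subsequence, then
$h_{j}=(i\omega_{j})^{-1}(\xi h_{j}-\nabla_{V}^{*}Y_{j}-r_{j})$ tends to zero in
distributions along it. This is impossible when the limit of $h_{j}$ is
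nonzero.

\begin{thebibliography}{99}

\bibitem{AAMN}
D.~Albritton, S.~Armstrong, J.-C. Mourrat, and M.~Novack.
Variational methods for the kinetic Fokker--Planck equation.
\emph{Analysis \& PDE}, 17, 2024.

\bibitem{Anosov}
D.~V. Anosov.
Geodesic flows on closed Riemannian manifolds of negative curvature.
\emph{Proc. Steklov Inst. Math.}, 90, 1967.

\bibitem{AE}
A.~Arnold and J.~Erb.
Sharp entropy decay for hypocoercive and non-symmetric Fokker--Planck equations with linear drift.
arXiv:1409.5425, 2014.

\bibitem{BL}
J.-M. Bismut and G.~Lebeau.
\emph{The Hypoelliptic Laplacian and Ray--Singer Metrics}.
Princeton University Press, 2008.

\bibitem{CLW}
Y.~Cao, J.~Lu, and L.~Wang.
On explicit $L^{2}$-convergence rate estimate for underdamped Langevin dynamics.
\emph{Arch. Rational Mech. Anal.}, 247, 2023.

\bibitem{CKRZ}
P.~Constantin, A.~Kiselev, L.~Ryzhik, and A.~Zlato\v{s}.
Diffusion and mixing in fluid flow.
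\emph{Annals of Mathematics}, 168:643--674, 2008.

\bibitem{EN}
K.-J. Engel and R.~Nagel.
\emph{One-Parameter Semigroups for Linear Evolution Equations}.
Springer, 2000.

\bibitem{FHPS}
B.~Franke, C.-R. Hwang, H.-M. Pai, and S.-J. Sheu.
The behavior of the spectral gap under growing drift.
\emph{Trans. Amer. Math. Soc.}, 362:1325--1350, 2010.

\bibitem{GW}
L.~Gao and L.~Wang.
Quantum entropy contraction and factorization from hypercontractivity.
arXiv:2609.20753, 2026.

\bibitem{Gross}
L.~Gross.
Logarithmic Sobolev inequalities.
\emph{Amer. J. Math.}, 97:1061--1083, 1975.

\bibitem{GMM}
M.~P. Gualdani, S.~Mischler, and C.~Mouhot.
Factorization of non-symmetric operators and exponential $H$-theorem.
\emph{M\'em. Soc. Math. France}, 153, 2017.

\bibitem{HelfferNier}
B.~Helffer and F.~Nier.
\emph{Hypoelliptic Estimates and Spectral Theory for Fokker--Planck Operators and Witten Laplacians}.
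Lecture Notes in Mathematics 1862, Springer, 2005.

\bibitem{HerauNier}
F.~H\'erau and F.~Nier.
Isotropic hypoellipticity and trend to equilibrium for the Fokker--Planck equation with a high-degree potential.
\emph{Arch. Rational Mech. Anal.}, 171:151--218, 2004.

\bibitem{IOS}
A.~Iacobucci, S.~Olla, and G.~Stoltz.
Convergence rates for nonequilibrium Langevin dynamics.
arXiv:1702.03685, 2017.

\bibitem{Kato}
T.~Kato.
\emph{Perturbation Theory for Linear Operators}.
Springer, 2nd edition, 1976.

\bibitem{Lu}
J.~Lu.
A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics.
arXiv:2605.01933, 2026.

\bibitem{NSW1}
F.~Nier, X.~Sang, and F.~White.
Global subelliptic estimates for geometric Kramers--Fokker--Planck operators on closed manifolds.
arXiv:2402.07511, 2024.

\bibitem{NSW2}
F.~Nier, X.~Sang, and F.~White.
A Grushin problem for Bismut's hypoelliptic Laplacian.
arXiv:2405.08389, 2024.

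\bibitem{PP}
A.~Pascucci and S.~Polidoro.
The Moser's iterative method for a class of ultraparabolic equations.
\emph{Commun. Contemp. Math.}, 6:395--417, 2004.

\bibitem{RT}
Q.~Ren and Z.~Tao.
Spectral asymptotics for kinetic Brownian motion on Riemannian manifolds.
arXiv:2212.05394, 2022.

\bibitem{Rothaus}
O.~S. Rothaus.
Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities.
\emph{J. Funct. Anal.}, 64:296--313, 1985.

\bibitem{Salez}
J.~Salez.
Hyper-contractivity and entropy decay in discrete time.
arXiv:2602.17305, 2026.

\bibitem{V09}
C.~Villani.
Hypocoercivity.
\emph{Mem. Amer. Math. Soc.}, 202(950), 2009.

\bibitem{V26}
C.~Villani.
On the kinetic Fokker--Planck equation in curved geometry.
arXiv:2608.14904, 2026.

\bibitem{Wei}
D.~Wei.
Diffusion and mixing in fluid flow via the resolvent estimate.
\emph{Sci. China Math.}, 64:507--518, 2021.

\end{thebibliography}
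\end{document}
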